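\documentclass[10pt]{article}

\usepackage{amssymb,amsthm,amsmath,mathtools,enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[left=2cm,right=2cm,top=1.9cm,bottom=2.4cm]{geometry}

\numberwithin{equation}{subsection}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corl}[theo]{Corollary}
\newtheorem{claim}{Claim}[theo]
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\KL}{\mathrm{D}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{The Blocking Lemma and Property B}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
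\maketitle

\begin{abstract}
Let $m(n)$ be the least number of edges in an $n$-uniform hypergraph that is not $2$-colorable. Erd\H{o}s and Lov\'asz conjectured in 1975 that $m(n)$ has order $n2^n$. The best published lower bound, due to Radhakrishnan and Srinivasan, is $\Omega(\sqrt{n/\log n}\,2^n)$. We prove that $m(n)\geq n^{1-o(1)}2^n$, which is the conjectured lower bound up to a factor $n^{o(1)}$. More generally, for fixed $r\geq 2$ and $\eps>0$ and for large $n$, every $n$-uniform hypergraph with at most $n^{1-\eps}r^n$ edges is $r$-colorable. Our main tool, the Blocking Lemma, implies that in a random coloring of such a hypergraph, almost every vertex of every monochromatic edge can be recolored without creating a new monochromatic edge. Its proof is information-theoretic and assumes nothing about how the edges overlap.
\end{abstract}

\tableofcontents

\section{Introduction}

Hypergraph coloring is among the oldest test problems for the probabilistic method. A hypergraph is \emph{$r$-colorable} if its vertices can be colored with $r$ colors so that no edge is monochromatic; $2$-colorability is also called \emph{Property~B}. Let $m(n,r)$ be the least number of edges in an $n$-uniform hypergraph that is not $r$-colorable. The problem of estimating $m(n)\coloneqq m(n,2)$ goes back to Erd\H{o}s and Hajnal~\cite{EH}, and Erd\H{o}s~\cite{E63,E64} proved that $2^{n-1}\leq m(n)=O(n^22^n)$. In the paper that introduced the Lov\'asz Local Lemma (the LLL), Erd\H{o}s and Lov\'asz~\cite{EL} proposed $n2^n$ as the true order of magnitude. Beck~\cite{Beck} showed that $m(n)\geq n^{1/3-o(1)}2^n$ by recoloring a random coloring. The strongest published bound is the following; see~\cite{RC} for a survey.

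\begin{theo}[Radhakrishnan--Srinivasan~\cite{RS} for $r=2$; Cherkashin--Kozik~\cite{CK}]
For every fixed $r\geq2$,
$$m(n,r)=\Omega\left((n/\log n)^{(r-1)/r}\,r^n\right).$$
\end{theo}

General refinements of the LLL have not closed the gap. For instance, $2$-coloring is the first example in Bernshteyn's paper on the Local Cut Lemma~\cite{Ber}, where it is noted that the resulting degree condition is weaker than the one in~\cite{RS}. Kozik and Shabanov~\cite{KS} gained a full factor of $n$ over the LLL, but only for hypergraphs in which two edges share at most one vertex. We reach the exponent predicted by Erd\H{o}s and Lov\'asz for arbitrary hypergraphs.

\begin{theo}\label{theo:main}
Fix $r\geq2$ and $\eps>0$. If $n$ is large enough, then every $n$-uniform hypergraph with at most $n^{1-\eps}r^n$ edges is $r$-colorable. That is, $m(n,r)\geq n^{1-o(1)}r^n$.
\end{theo}

This does not settle the conjecture in full: we do not remove the factor $n^{o(1)}$, and we do not improve the upper bound.

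To see where the square root comes from, color a hypergraph with $k2^n$ edges red and blue at random. About $k$ edges are red and about $k$ are blue. Call a red vertex \emph{blocked} if turning it blue completes a blue edge. A red edge has $O(k)$ blocked vertices on average, so Markov's inequality bounds the probability that all its vertices are blocked by $O(k/n)$. A union bound over the red edges then needs $k^2=O(n)$. Our main tool, the \emph{Blocking Lemma}, replaces Markov's inequality here. It implies that the event ``some red edge has $n^{1-o(1)}$ blocked vertices, yet at most $n^{1-\eps}$ edges are blue'' is less likely than any power of $1/n$.

The idea of the proof is to resample the colors of a heavily blocked red edge $A$, as in the algorithm of Moser and Tardos~\cite{MT}. Many blue edges appear, and nearly all of them meet $A$. The new coloring retains only $O(\log n)$ bits of information about $A$. From this we deduce that, after suitable conditioning, the blue edges also tend to meet an \emph{independent} copy of $A$. We then show that independent random edges of this kind which often meet must often meet in $j$ vertices, for every fixed $j$. If only a sparse random set of vertices is resampled, a first moment bound rules this out.

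Several ingredients are borrowed. Reserving a few vertices for a second round of coloring comes from~\cite{Beck,RS}. Lemma~\ref{lemma:level} adapts the entropy proof of the level-one inequality by Impagliazzo, Moore, and Russell~\cite{IMR}. Conditioning on random samples to weaken correlations is due to Montanari~\cite{Mon} and to Raghavendra and Tan~\cite{RT}, and we compare with a planted distribution as in~\cite{AC}. The summation over scales in Subsection~\ref{subsec:inter} was suggested by the behavior of directed polymers in the marginal dimension~\cite{Lac}. Section~\ref{sec:BL} contains the statement and proof of the Blocking Lemma. We deduce Theorem~\ref{theo:main} in Subsection~\ref{subsec:color} and give a consequence for list coloring in Subsection~\ref{subsec:list}.

\section{The Blocking Lemma}\label{sec:BL}

\subsection{Statement of the Blocking Lemma}

Fix $r\geq2$ and let $p\coloneqq1/r$. All colorings use $r$ colors, two of which are called \emph{red} and \emph{blue}. Families of sets and hypergraphs are finite and may have repeated or empty members; all counts respect multiplicity. The \emph{weight} of a family $\cA$ is $\wt(\cA)\coloneqq\sum_{A\in\cA}p^{|A|}$. Given a coloring, the \emph{defect} of a set is the set of its vertices that are not blue.

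\begin{theo}[Blocking Lemma]\label{theo:BL}
For all $C\geq1$ and $0<\eps<1$, there is $\eta>0$ such that the following holds for large $n$. Let $|V|\leq n^C$, and let $\cA$, $\cB$ be families of subsets of $V$, each of weight at most $n^C$, with $|A|\leq n$ for all $A\in\cA$. Color $V$ uniformly at random, and let $d(T)$ be the number of members of $\cB$ with defect $T$. Then, with probability at least $1-n^{-C}$, every red $A\in\cA$ contains fewer than $n^{1-\eta}$ vertices $v$ such that
\begin{equation}\label{eq:heavy}
d(\{v\})>n^{\eps-1}d(\emptyset).
\end{equation}
\end{theo}

We use the following conventions. Logarithms are natural, $\Lambda\coloneqq\log\log n$, and $(x)_j\coloneqq x(x-1)\cdots(x-j+1)$. A \emph{$q$-random} subset contains each element independently with probability $q$. For a vector $\beta$, we write $\beta(S)\coloneqq\sum_{u\in S}\beta(u)$, and $\|\beta\|$ is the Euclidean norm. In asymptotic statements the parameter tends to infinity, possibly along a subsequence. Since one may take the worst instance for each value of the parameter, such statements hold uniformly over all instances that satisfy the hypotheses with the same constants and the same $o(1)$ terms.

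Entropy, mutual information, and relative entropy are denoted by $\Ent$, $\Inf$, and $\KL$; see~\cite{CT} for their basic properties. For probability measures $\nu$, $\nu'$ and a function $f$ with values in $[0,1]$, we have
\begin{equation}\label{eq:pinsker}
|\E_\nu f-\E_{\nu'}f|\leq\sqrt{\KL(\nu\|\nu')}\qquad\text{and}\qquad\E_{\nu'}f\leq2\E_\nu f+2\KL(\nu\|\nu').
\end{equation}
The first bound is Pinsker's inequality. The second holds because $-\E_\nu f\leq\KL(\nu\|\nu')+\log\E_{\nu'}e^{-f}$ and $e^{-f}\leq1-f/2$. Relative entropy with respect to a product measure is superadditive over coordinates. Hence, if a random set $S$ has law $\nu$, and $\nu'$ is a product measure with vector of marginals $q$, then
\begin{equation}\label{eq:product}
\|\E\one_S-q\|^2\leq\KL(\nu\|\nu').
\end{equation}

\subsection{Hidden sets}

In this subsection and the next, $U$ is a set of size $n^{O(1)}$ and $\pi$ is the law of its $p$-random subset. The following definition describes a monochromatic edge found in a nearly uniform coloring.

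\begin{defn}
Let $t\geq1$. A random set $A\subseteq U$ is \emph{$t$-hidden} if there is a coupling of random sets $A\subseteq\hat A\subseteq R\subseteq U$ such that $\hat A$ takes values in a family of weight at most $e^t$, and the law of $R$ is at most $e^t\pi$ pointwise.
\end{defn}

Two properties are immediate. A random subset of a $t$-hidden set is $t$-hidden. If $A$ is $t$-hidden and the law of $A'$ is at most $e^s$ times that of $A$, then $A'$ is $(t+s)$-hidden; this covers conditioning on an event of probability at least $e^{-s}$.

Write $\mu_A(u)\coloneqq\Pr(u\in A)$ and $\mu_A^Y(u)\coloneqq\Pr(u\in A\mid Y)$.

\begin{lemma}\label{lemma:level}
Every $t$-hidden set $A$ can be coupled with a random variable $X$ so that, whenever $Y$ is independent of $X$ given $A$,
$$\E\|\mu_A^{Y,X}\|^2=O(t+\Ent(Y))\qquad\text{and}\qquad\E\|\mu_A^Y\|^2=O(t+\Inf(Y;X)).$$
In particular, $\|\mu_A\|^2=O(t)$.
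\end{lemma}
\begin{proof}
Obtain $X$ from $R$ by resampling each coordinate from $\pi$, independently with probability $1/2$. We may assume that $Y$, $A$, $\hat A$, $R$, $X$ is a Markov chain. Let $\pi_{\hat A}$ be $\pi$ conditioned on containing $\hat A$. We have $\KL(R\|\pi)\leq t$ and, by Jensen's inequality,
$$\E\,\KL\big((R\mid\hat A)\,\big\|\,\pi_{\hat A}\big)\leq t+\E\log\frac{p^{|\hat A|}}{\Pr(\hat A)}\leq2t.$$
If $R$ had law $\pi$, then its law given $X$ would be a product measure with marginals $q(u)\in\{p/2,(1+p)/2\}$. If it had law $\pi_{\hat A}$, the marginals would be $q+(1-q)\one_{\hat A}$. So the chain rule and~\eqref{eq:product} give
$$\E\big\|\E[\one_R\mid Y,X]-q\big\|^2\leq t+\Ent(Y),\qquad\E\big\|\E[\one_R\mid\hat A,X]-q-(1-q)\one_{\hat A}\big\|^2\leq2t.$$
Take the conditional expectation of the second vector given $(Y,X)$ and subtract it from the first. The result is $(1-q)\mu_{\hat A}^{Y,X}\geq\mu_A^{Y,X}/4$, which proves the first bound. The second follows in the same way from
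$$\E\big\|\E[\one_X\mid Y]-p\big\|^2\leq t+\Inf(Y;X),\qquad\E\big\|\E[\one_X\mid\hat A]-p-\tfrac{1-p}2\one_{\hat A}\big\|^2\leq2t.\qedhere$$
\end{proof}

Let $\beta\geq0$ be a vector with $\beta(A)>0$ always. A \emph{$\beta$-sample} of $A$ is a sequence $v_1,v_2,\ldots$ of elements of $A$ that are independent given $A$, each equal to $u\in A$ with probability $\beta(u)/\beta(A)$. Put $Y_J\coloneqq(v_1,\ldots,v_J)$ and $h_J\coloneqq\Ent(v_{J+1}\mid Y_J)$, so that
$$h_J-h_{J+1}=\Inf(v_{J+1};v_{J+2}\mid Y_J)\geq0.$$
Lemma~\ref{lemma:level} gives $\E\|\mu_A^{Y_J}\|^2=O(t+J\log n)$. When $A$ is confined to a small set, $\log n$ can be replaced by $\Lambda$.

\begin{lemma}\label{lemma:confined}
Suppose that $A$ is $O(J)$-hidden and that always $\beta(A)=\Theta(1)$ and $A\subseteq F$, where $F$ is a fixed set with $\Sigma\coloneqq\sum_{u\in F}\beta(u)^2\leq(\log n)^{O(1)}/J$. Then $h_0-h_J=O(\Lambda)$ and $\E\|\mu_A^{Y_J}\|^2=O(J\Lambda)$.
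\end{lemma}
\begin{proof}
Take $X$ from Lemma~\ref{lemma:level}, and let $v\coloneqq v_{J+1}$ and $\mu\coloneqq\mu_A^{Y_J,X}$. Then $\E\|\mu\|^2=O(J\log n)$ and $\Pr(v=u\mid Y_J,X)=O(\beta(u)\mu(u))$. Also $h_0\leq\E\log(\Sigma/\beta(v)^2)$, because $\beta^2/\Sigma$ is a probability distribution on $F$. By Jensen's inequality,
$$h_0-\Ent(v\mid Y_J,X)\leq\E\log\frac{\Sigma\mu(v)}{\beta(v)}+O(1)\leq\log\big(\Sigma\,\E\|\mu\|^2\big)+O(1)\leq O(\Lambda).$$
This bounds $h_0-h_J$. Moreover, $\Inf(Y_J;X)\leq Jh_0-J\,\Ent(v\mid Y_J,X)=O(J\Lambda)$, and the second bound of Lemma~\ref{lemma:level} finishes the proof.
\end{proof}

\subsection{Intersections of hidden sets}\label{subsec:inter}

A pair $(A,B)$ of \emph{independent} random subsets of $U$ is \emph{$t$-admissible} if $A$ is $O(t)$-hidden, $B$ is $O(\log n)$-hidden,
$$t\|\mu_B\|_\infty\leq n^{-\Omega(1)},\qquad\text{and}\qquad\E|A\cap B|=\Omega(1).$$
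It is \emph{admissible} if it is $t$-admissible for some $t=t(n)\geq1$.

\begin{prop}\label{prop:inter}
If $(A,B)$ is admissible, then $\E(|A\cap B|)_j=\Omega(1)$ for every fixed $j\geq1$.
\end{prop}
\begin{proof}
We use induction on $j$; the case $j=1$ is part of the definition. Assume the statement for $j$, and call an admissible pair \emph{bad} if $\Xi\coloneqq\E(|A\cap B|)_{j+1}=o(1)$. We must show that bad pairs do not exist. We will see that in a bad pair, $B$ has strongly correlated pairs of vertices at $\Omega(\log n)$ different scales, which Lemma~\ref{lemma:confined} does not allow.

Write $\beta\coloneqq\mu_B$. If $0\leq\alpha\leq\mu_A$, then $\alpha(B)\leq\E[|A\cap B|\mid B]$. Since $(x-j)_+^2\leq(x)_{j+1}$ for integers $x\geq0$, Jensen's inequality gives
\begin{equation}\label{eq:tail}
\E\big[\alpha(B)^2\one_{\alpha(B)>2j}\big]\leq4\,\E(\alpha(B)-j)_+^2\leq4\Xi.
\end{equation}
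The same holds for $\beta(A)$. Call a bad pair \emph{regular} if always $\beta(A)=\Theta(1)$ and $\beta(u)\geq1/(n|U|)$ for all $u\in A$. Any bad pair can be made regular: delete from $A$ the vertices with $\beta(u)<1/(n|U|)$, and condition on $c\leq\beta(A)\leq2j$. For a small constant $c>0$, this event has probability $\Omega(1)$, so $\mu_A$ grows by at most a constant factor.

Let $b(v,u)\coloneqq\Pr(v,u\in B)$. For $M>0$, let $\Gamma_M(v)\coloneqq\{u:b(v,u)>M\beta(v)\beta(u)\}$ and
$$\Psi_M(\alpha)\coloneqq\sum_v\sum_{u\in\Gamma_M(v)}\alpha(v)\alpha(u)b(v,u),\qquad\Phi_M(\alpha)\coloneqq M\sum_v\sum_{u\in\Gamma_M(v)}\alpha(v)\beta(u)b(v,u).$$
If $\beta(v)\geq1/(n|U|)$, then $B$ conditioned on containing $v$ is $O(\log n)$-hidden, so by Lemma~\ref{lemma:level},
\begin{equation}\label{eq:link}
\sum_u\big(b(v,u)/\beta(v)\big)^2=O(\log n).
\end{equation}
Therefore, for a regular bad pair and any $M$,
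\begin{equation}\label{eq:crude}
\Phi_M(\mu_A)\leq\sum_v\mu_A(v)\beta(v)\cdot O(\log n)=O(\log n).
\end{equation}

\begin{claim}\label{claim:one}
Let $(A,B)$ be a regular bad pair and take a $\beta$-sample of $A$. Suppose that $J\|\beta\|_\infty\leq n^{-\Omega(1)}$, $0<M\leq J/2$, and $M(h_J-h_{J+1})=o(1)$. For $a>0$, put
$$Y\coloneqq Y_J,\qquad G\coloneqq\{u:\mu_A^Y(u)\leq a\beta(u)\},\qquad\alpha\coloneqq\mu_A^Y\one_G.$$
If $\Pr(v_{J+1}\in G)=\Omega(1)$, then $\E\Psi_M(\alpha)=\Omega(1)$ and $\Phi_M(\mu_A)=\Omega(M/a)$.
\end{claim}
\begin{proof}
Let $k(v,u)\coloneqq b(v,u)/(\beta(v)\beta(u))$ and $\bar k(u)\coloneqq\frac1J\sum_{i\leq J}k(v_i,u)$. We first show that
\begin{equation}\label{eq:kbar}
\E\min\{1,\bar k(v_{J+1})\}=o(1).
\end{equation}
Given $Y$, let $A_Y$ have the conditional law of $A$. Independently, choose $i\leq J$ uniformly and take $B$ conditioned on containing $v_i$. This set has marginals $\beta\bar k$. Thin it at random so that the marginals become $\beta\min\{1,\bar k\}$, delete $v_1,\ldots,v_J$, and call the result $B_Y$. The set $B_Y$ is $O(\log n)$-hidden. If $A$ is $t$-hidden, then $A_Y$ is $O(t+J\log n)$-hidden with probability $1-o(1)$. The quantity $\E[|A_Y\cap B_Y|\mid Y]$ is $O(1)$, and its mean is at least $\Omega(1)\cdot\E\min\{1,\bar k(v_{J+1})\}-J\|\beta\|_\infty$. So if~\eqref{eq:kbar} fails, then along a subsequence $(A_Y,B_Y)$ is admissible with probability $\Omega(1)$, and $\E(|A_Y\cap B_Y|)_j=\Omega(1)$ by the induction hypothesis. But averaging over $Y$ gives
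$$\E(|A_Y\cap B_Y|)_j\leq\E\sum_{v\in A}\frac{\beta(v)}{\beta(A)}\cdot\frac{\one_{v\in B}}{\beta(v)}\,(|A\cap B|-1)_j=O(\Xi)=o(1).$$
This proves~\eqref{eq:kbar}.

Let $v\coloneqq v_{J+1}$, $u\coloneqq v_{J+2}$, and $G_0\coloneqq\{\bar k\leq1/2\}$. Then $\Pr(u\in G_0)=1-o(1)$. By exchangeability, the sequence $g_i\coloneqq\E\min\{J,\sum_{l\leq i}k(v_l,u)\}$, $0\leq i\leq J+1$, has nonincreasing increments. Hence
$$\E\big[\one_{G_0}(u)\min\{k(v,u),M\}\big]\leq g_{J+1}-g_J\leq g_J/J=o(1).$$
Given $Y$, let $\rho$ be the law of $v$, and let $v'$, $u'$ be independent with law $\rho$. By the second inequality in~\eqref{eq:pinsker},
$$\E\big[\one_{G_0}(u')\min\{k(v',u'),M\}\big]\leq o(1)+2M(h_J-h_{J+1})=o(1).$$
On the other hand, with $G_1\coloneqq G\cap G_0$,
$$\E\big[\one_{G_1}(v')\one_{G_1}(u')k(v',u')\big]=\E\bigg(\sum_{z\in B\cap G_1}\frac{\rho(z)}{\beta(z)}\bigg)^2\geq\big(\E\rho(G_1)\big)^2=\Omega(1).$$
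Thus the pairs with $k(v',u')>M$ contribute $\Omega(1)$ to the last expectation. As $\rho=O(\beta\mu_A^Y)$, we get $\E\Psi_M(\alpha)=\Omega(1)$. Finally, $\Psi_M(\alpha)\leq(a/M)\Phi_M(\alpha)$ and $\E\alpha\leq\mu_A$.
\end{proof}

\begin{claim}\label{claim:two}
Let $(A,B)$ be bad and $t$-admissible. If $M\geq t\log^2n$ and $M\|\beta\|_\infty\leq n^{-\Omega(1)}$, then $\Phi_M(\mu_A)=\Omega(\Lambda^{-4})$. Moreover, there is a bad $(M\log^2n)$-admissible pair $(A',B)$ with $\mu_{A'}\leq\Lambda^4M\beta$ and $\Psi_M(\mu_{A'})=\Omega(1)$.
\end{claim}
\begin{proof}
We may assume that the pair is regular. Let $J\coloneqq\lceil M/\log^2n\rceil$. Since $h_0=O(\log n)$, some $J_1\in[J,2J)$ satisfies $h_{J_1}-h_{J_1+1}=O(\log n/J)$. Apply Claim~\ref{claim:one} with $J_1$, $J/\log^2n$, and $J/\log^4n$ in place of $J$, $M$, and $a$. Its conclusion would contradict~\eqref{eq:crude}, so $\Pr(v_{J_1+1}\in G)=o(1)$. Thus the set $F\coloneqq U\setminus G$, which is determined by $Y\coloneqq Y_{J_1}$, satisfies
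$$\E\beta(A\setminus F)=o(1)\qquad\text{and}\qquad\sum_{u\in F}\beta(u)^2\leq\frac{\log^4n}J\sum_u\beta(u)\mu_A^Y(u)=O\bigg(\frac{\log^6n}M\bigg).$$
With probability $1-o(1)$, the value $y$ of $Y$ has three properties: its probability is at least $n^{-O(J)}$, the conditional value of $\Xi$ is $o(1)$, and the event $\beta(A\cap F)\geq\beta(A)/2$ has conditional probability at least $1/2$. For such $y$, let $A_y$ be $A\cap F$ conditioned on $Y=y$ and on this event. Then $(A_y,B)$ is regular, bad, and $M$-admissible.

Take a fresh $\beta$-sample of $A_y$, and apply Lemma~\ref{lemma:confined} with $2\lceil M\Lambda^2\rceil$ samples. We find $J_2=\Theta(M\Lambda^2)$ such that $M(h_{J_2}-h_{J_2+1})=O(1/\Lambda)$, and such that the marginals $\mu$ of $A_y$ given the first $J_2$ samples satisfy $\E\|\mu\|^2=O(M\Lambda^3)$. For $a\coloneqq M\Lambda^4$, the next sample $v$ has $\mu(v)>a\beta(v)$ with probability $O(\E\|\mu\|^2/a)=o(1)$. Claim~\ref{claim:one} now gives $\Phi_M(\mu_{A_y})=\Omega(\Lambda^{-4})$. Averaging over $y$ proves the first assertion.

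For the second, fix $y$, and let $G$ and $\alpha$ come from this last use of Claim~\ref{claim:one}, so that $\E\Psi_M(\alpha)=\Omega(1)$. Let $\Xi'$ be the conditional expectation of $(|A_y\cap B|)_{j+1}$ given the $J_2$ samples. Then $\E\Xi'=o(1)$, and $\Psi_M(\alpha)\leq\E_B\,\alpha(B)^2\leq4j^2+4\Xi'$ by~\eqref{eq:tail}. Hence some value of the samples, of probability at least $n^{-O(J_2)}$, has $\Xi'=o(1)$ and $\Psi_M(\alpha)=\Omega(1)$. Let $A'$ be $A_y\cap G$ conditioned on this value. It is $O(J_2\log n)$-hidden, $\mu_{A'}=\alpha$, and, again by~\eqref{eq:tail}, $\E|A'\cap B|=\E\alpha(B)\geq(\Psi_M(\alpha)-4\Xi')/(2j)=\Omega(1)$.
\end{proof}

Now suppose that $(A,B)$ is bad and $t$-admissible. Take $A'$ from Claim~\ref{claim:two} with $M\coloneqq t\log^2n$. Let $\alpha\coloneqq\mu_{A'}$ and $M_0\coloneqq t\log^7n$. The symbols $\beta'$, $b'$, $\Gamma'$, $\Phi'$ below refer to $B'$ in place of $B$.

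\begin{claim}\label{claim:three}
There is a bad $(t\log^4n)$-admissible pair $(A',B')$ such that
$$\sum_v\sum_{u\in\Gamma'_{M_0}(v)}\alpha(v)\frac{b'(v,u)^2}{\beta'(v)}=O(\Lambda).$$
\end{claim}
\begin{proof}
When $\alpha(B)>0$, choose $z_0\in B$ with probability proportional to $\alpha$ and let $B_1\coloneqq B\cap\Gamma_M(z_0)$; otherwise let $B_1\coloneqq\emptyset$. Then $\E[\alpha(B)\alpha(B_1)]=\Psi_M(\alpha)=\Omega(1)$. By~\eqref{eq:tail}, the event $c\leq\alpha(B_1)\leq2j$ has probability $\Omega(1)$ for some constant $c>0$. Remove from this event every value of $z_0$ that contributes less than $1/(n|U|)$ to its probability, and condition on what remains.

Given $z_0$, the set $B_1$ is $O(\log n)$-hidden and lies in $\Gamma_M(z_0)$. For $u\in\Gamma_M(z_0)$ we have $\alpha(u)\leq\Lambda^4b(z_0,u)/\beta(z_0)$, so~\eqref{eq:link} gives $\sum_{u\in\Gamma_M(z_0)}\alpha(u)^2=O(\Lambda^8\log n)$. Thus Lemma~\ref{lemma:confined} applies to an $\alpha$-sample $z_1,z_2,\ldots$ of $B_1$, with $J=\lceil\log^2n\rceil$. The successive conditional marginals form a martingale, and its increments are orthogonal. So there is $i<J$ such that, with $Z\coloneqq(z_0,\ldots,z_i)$, $z\coloneqq z_{i+1}$, and $\Delta\coloneqq\mu_{B_1}^{Z,z}-\mu_{B_1}^Z$,
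$$\E\|\mu_{B_1}^Z\|^2=O(\Lambda\log^2n)\qquad\text{and}\qquad\E\|\Delta\|^2=O(\Lambda).$$
Let $B_2\coloneqq\{u\in B_1:\mu_{B_1}^Z(u)\leq\alpha(u)\log^3n\}$. Then $\E\alpha(B_1\setminus B_2)\leq\E\|\mu_{B_1}^Z\|^2/\log^3n=o(1)$. Let $B'$ consist of those $u\in B_2$ with $\mu_{B_2}(u)\geq c'\beta(u)$. If $c'>0$ is a small enough constant, then $\E\alpha(B')=\Omega(1)$. Since $B'\subseteq B$ and we conditioned on an event of probability $\Omega(1)$, the pair $(A',B')$ is bad and $(t\log^4n)$-admissible, and $\beta'=\Theta(\beta)$ on the support of $\beta'$.

Let $\nu(v)\coloneqq\Pr(z=v)=O(\alpha(v)\beta(v))$ and $e(v,u)\coloneqq\E[|\Delta(u)|\mid z=v]$. As $\alpha(u)\log^3n\leq\beta(u)\,t\log^6n$, we have
$$\alpha(v)b'(v,u)\leq2j\Pr(z=v,\ u\in B_2)\leq2j\,\nu(v)\big(\beta(u)\,t\log^6n+e(v,u)\big).$$
If $u\in\Gamma'_{M_0}(v)$, the left-hand side is $\Omega(\alpha(v)\beta(v)\beta(u)\,t\log^7n)$, so the first term on the right is negligible. Hence $\alpha(v)b'(v,u)=O(\nu(v)e(v,u))$ and, when $\alpha(v)>0$, also $b'(v,u)/\beta'(v)=O(e(v,u))$. The sum in the claim is therefore $O(\sum_{v,u}\nu(v)e(v,u)^2)=O(\E\|\Delta\|^2)=O(\Lambda)$.
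\end{proof}

Let $M$ range over $M_0,2M_0,4M_0,\ldots$. For fixed $v$ and $u$, the sum of $M\beta'(u)$ over those $M$ with $u\in\Gamma'_M(v)$ is at most $2b'(v,u)/\beta'(v)$. By Claim~\ref{claim:three}, $\sum_M\Phi'_M(\alpha)=O(\Lambda)$. However, Claim~\ref{claim:two} applied to $(A',B')$ shows that $\Omega(\log n)$ terms of this sum are $\Omega(\Lambda^{-4})$. This contradiction proves Proposition~\ref{prop:inter}.
\end{proof}

\subsection{Clean configurations}

Given a coloring, a family $\cB$, and a set $P$, let $\cB\langle P\rangle$ be the hypergraph on $P$ whose edges are those defects of members of $\cB$ that are contained in $P$. We first rule out the case in which this hypergraph has many vertices that lie mostly in singleton edges.

\begin{defn}
Let $\theta>0$. A hypergraph is \emph{$(\ell,\eta,\theta)$-clean} if:
\begin{enumerate}[(C1)]
\item at least $\ell^{1-\eta}$ vertices have degree at least $\theta$;
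\item at most $\ell^{1-2\eta}$ vertices lie in more than $\theta\ell^{-2\eta}$ edges of size at least $2$;
\item it has at most $\theta\ell^2$ edges, of which at most $\theta\ell^{1-2\eta}$ are empty.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:clean}
Fix $C\geq1$, $0<\eta\leq1/100$, and $j\geq1$, and let $\ell$ be large. Let $|Q|\leq\ell^C$, and let $\cA$, $\cB$ be families of subsets of $Q$, each of weight at most $\ell^C$, such that $|A|\leq\ell$ for all $A\in\cA$ and
\begin{equation}\label{eq:moment}
\sum_{A\in\cA}\sum_{B\in\cB}p^{|A|+|B|}(|A\cap B|)_j\leq\ell^{-3C-4}.
\end{equation}
Let $\mathfrak D$ be a set of at most $\exp(\ell^{1-80\eta})$ pairs $(\cB',\theta)$ with $\cB'\subseteq\cB$ and $\theta>0$. Let $\sigma$, $\xi$ be independent uniform colorings of $Q$, and let $P_A$ be the set of vertices of $A$ that are blue in $\xi$. Then the following event has probability less than $\ell^{-C}$: for some $A\in\cA$ that is red in $\sigma$ and some $(\cB',\theta)\in\mathfrak D$, the hypergraph $\cB'\langle P_A\rangle$, with defects taken in $\sigma$, is $(\ell,\eta,\theta)$-clean.
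\end{prop}
\begin{proof}
Suppose not. Let $\Pr$ denote probability conditioned on this event, and choose witnesses $A$ and $D=(\cB',\theta)$ as functions of $(\sigma,\xi)$. Let $\tau$ be the coloring that equals $\xi$ on $A$ and $\sigma$ elsewhere. We also use the \emph{planted} distribution $\Pr^*$, in which $A$ is chosen with probability $p^{|A|}/\wt(\cA)$, the coloring $\sigma$ is uniform subject to $A$ being red, and $\xi$ is uniform and independent. Pointwise,
\begin{equation}\label{eq:planted}
\Pr\leq\ell^C\wt(\cA)\,{\Pr}^*\leq\ell^{2C}\,{\Pr}^*.
\end{equation}

In this proof, a \emph{sample} equals each vertex of $A$ with probability $1/\ell$ and is a dummy symbol otherwise. Given $A$, samples are independent of each other and of everything else. An \emph{exploration} reveals a fixed number $L\geq0$ of samples. Before each sample and after the last, it also reveals $\sigma$ on a set determined by what has been seen so far. Let $W$ be the record of the exploration, $O$ the set on which $\sigma$ was revealed, and $U\coloneqq Q\setminus O$. Under $\Pr^*$, the coloring $\tau$ is uniform given $A$, and $\tau|_U$ is uniform given $(A,W)$. By~\eqref{eq:planted} and the chain rule, every exploration satisfies
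\begin{equation}\label{eq:forget}
\Inf(A;\tau|_U\mid W)\leq2C\log\ell.
\end{equation}

Let $v$ be a fresh sample. Choose an exploration that minimizes
$$\Ent(v\mid W)+\ell^{7\eta-1}L+\ell^{2\eta-1}\,\E|A\cap O|.$$
The trivial exploration has value $O(\log\ell)$, and there are finitely many explorations for each $L$. So a minimizer exists, and it satisfies
\begin{equation}\label{eq:cost}
L=O(\ell^{1-7\eta}\log\ell)\qquad\text{and}\qquad\E|A\cap O|=O(\ell^{1-2\eta}\log\ell).
\end{equation}
Put $\rho(u)\coloneqq\Pr(v=u\mid W)=\mu_A^W(u)/\ell$. Minimality means that a small amount of further information cannot distinguish a vertex of $A$ from a vertex drawn from $\rho$.

\begin{claim}\label{claim:transfer}
Let $O'\subseteq U$ be determined by $W$. Let $Z$ be determined by $(\sigma,\xi,W)$, with $\Ent(Z)\leq\kappa$, where $\kappa\geq\log\ell$. If a function $f\colon Q\to[0,1]$ is determined by $(W,\sigma|_{O'},\tau|_{U\setminus O'},Z)$, then
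$$\bigg|\frac{\E f(A)}\ell-\E\sum_u\rho(u)f(u)\bigg|=O\Big(\big(\ell^{2\eta-1}\E|A\cap O'|\big)^{1/2}+\big(\ell^{7\eta-1}\kappa\big)^{1/4}\Big).$$
\end{claim}
\begin{proof}
Let $W'\coloneqq(W,\sigma|_{O'})$ and $Z'\coloneqq(\tau|_{U\setminus O'},Z)$, and let $Y$ consist of $s$ further samples. Both $W'$ and $(W',Y)$ are records of explorations. By~\eqref{eq:forget}, $\Inf(Y;Z'\mid W')\leq\Inf(A;Z'\mid W')=O(\kappa)$. Hence
$$s\,\Ent(v\mid W',Z')\geq\Ent(Y\mid W',Z')\geq\Ent(Y\mid W')-O(\kappa)\geq s\,\Ent(v\mid W',Y)-O(\kappa).$$
Comparing our exploration with the one recorded by $(W',Y)$, we obtain
$$\Inf(v;W',Z'\mid W)\leq\ell^{2\eta-1}\E|A\cap O'|+\ell^{7\eta-1}s+O(\kappa/s).$$
Take $s\coloneqq\lceil(\kappa\ell^{1-7\eta})^{1/2}\rceil$ and apply Pinsker's inequality.
\end{proof}

Let $\cF$ consist of the members of $\cB'$ whose defect lies in $P_A\setminus O$. These are exactly the members that are blue in $\sigma$ on $O$ and blue in $\tau$ on $U$, so $\cF$ is determined by $(W,\tau|_U,D)$. For $u\in Q$, let $\deg(u)$ be the number of members of $\cF$ containing $u$. Note that a vertex of $A$ belongs to a set if and only if it belongs to its defect. Give each $B\in\cF$ the \emph{mass}
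$$x(B)\coloneqq\sum_{u\in B}\frac{\rho(u)}{\theta+\deg(u)},\qquad\text{so that}\qquad x(\cF)=\sum_u\rho(u)\frac{\deg(u)}{\theta+\deg(u)}\leq1.$$
By (C1) and (C2), at least $\ell^{1-\eta}-\ell^{1-2\eta}-|A\cap O|$ vertices $u\in A$ have $\deg(u)\geq\theta/2$. For $O'=\emptyset$ and $Z=D$, the error in Claim~\ref{claim:transfer} is $O(\ell^{-18\eta})$. Together with~\eqref{eq:cost}, this gives $\E x(\cF)=\Omega(\ell^{-\eta})$.

\begin{claim}\label{claim:sparse}
We can reset $x$ to $0$ for some values of $W$, and choose $O'\subseteq U$ determined by $W$, so that with $U'\coloneqq U\setminus O'$,
$$\gamma\coloneqq\E x(\cF)=\Omega(\ell^{-\eta}),\qquad\E|A\cap O'|\leq\ell^{1-6\eta},\qquad\E\sum_{B\in\cF}x(B)\,\ell\rho(B\cap U')=o(\gamma).$$
\end{claim}
\begin{proof}
For $B\in\cB$, let $\omega(B)\coloneqq p^{|B\cap U|}$ if $B\cap O$ is blue in $\sigma$, and $\omega(B)\coloneqq0$ otherwise. Then $\omega(B)\leq\Pr^*(B\text{ is blue in }\tau\mid A,W)$, so $\E^*[\omega(B)\mid A]\leq p^{|B|}$. With probability $1-O(1/\ell)$, the value $w$ of $W$ has the following properties:
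\begin{enumerate}[(a)]
\item given $w$, the law of $\tau|_U$ is at most $\ell^{2C+1}$ times the uniform law;
\item $\sum_B\omega(B)\leq\ell^{3C+1}$ and $\E[\sum_B\omega(B)(|A\cap B|)_j\mid w]\leq\ell^{-2C-3}$;
\item given $w$, the set $A\cap U$ is $O(\ell^{1-7\eta}\log^2\ell)$-hidden.
\end{enumerate}
Indeed, (a) holds whenever $\Pr(w)\geq\Pr^*(w)/\ell$, and (b) follows from~\eqref{eq:moment}, \eqref{eq:planted}, and Markov's inequality. For (c), let $\Pr^\circ$ be the law of $(\sigma,W)$ when $\sigma$ is uniform and the samples are replaced by independent uniform symbols. Then $\Pr\leq\lambda\Pr^\circ$, where $\lambda\coloneqq\ell^C(|Q|+1)^L$. Under $\Pr^\circ$, the coloring $\sigma|_U$ is uniform given $W$, and the traces on $U$ of the members of $\cA$ that are red on $O$ have expected weight $\wt(\cA)$. So, outside an event of probability $2/\ell$, these traces have weight at most $\lambda\ell^{C+1}$, and the law of $\sigma|_U$ given $w$ is at most $\lambda\ell$ times uniform. Now (c) follows from~\eqref{eq:cost}.

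If one of (a)--(c) fails, or if $g(w)\coloneqq\E[x(\cF)\mid w]<\ell^{-2\eta}$, reset $x$ to $0$ and let $O'\coloneqq\emptyset$. This lowers $\E x(\cF)$ by $O(\ell^{-2\eta})$.

Fix any other $w$, and let $\mathbf B$ equal $B\in\cB$ with probability $\E[x(B)\mid w]/g(w)$, where $x=0$ outside $\cF$. We can generate $\mathbf B$ by reweighting the conditional distribution by $x(\cF)/g(w)\leq\ell$ and then choosing a member of $\cF$ in proportion to its mass. By (a), the law of $\tau|_U$ is then at most $\ell^{2C+2}$ times uniform. Hence $\Pr(\mathbf B=B)\leq\ell^{2C+2}\omega(B)$, and, by (b), $\mathbf B\cap U$ is $O(\log\ell)$-hidden. Now take $\mathbf B$ independent of $A$, where $A$ is conditioned on $w$. By (b), $\E(|A\cap\mathbf B|)_j\leq1/\ell$. Thin $\mathbf B\cap U$ so that its marginals become $\min\{\mu_{\mathbf B},\ell^{6\eta-1}\}$. By (c) and Proposition~\ref{prop:inter}, with $\ell$ in place of $n$, the expected size of its intersection with $A\cap U$ must be $o(1)$:
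$$\sum_{u\in U}\ell\rho(u)\min\{\mu_{\mathbf B}(u),\ell^{6\eta-1}\}=o(1).$$
The set $O'\coloneqq\{u\in U:\mu_{\mathbf B}(u)>\ell^{6\eta-1}\}$ has the required properties.
\end{proof}

Let $h\coloneqq\ell^{1-16\eta}$. Assign each member of $\cF$ with nonempty defect to one vertex of its defect, and let $H\subseteq A$ be the set of vertices that receive mass greater than $1/h$. Then $|H|\leq h$. We split $\cF$ into three classes and show that each has expected mass $o(\gamma)$, which contradicts the definition of $\gamma$.

\emph{Members with empty defect.} Let $x'(B)$ be the part of $x(B)$ that comes from the vertices $u\in U'$. The remaining parts add up to at most $\rho(O\cup O')$, whose expectation is $O(\ell^{-2\eta}\log\ell)$. Since $x'(B)\leq\min\{x(B),\rho(B\cap U')/\theta\}$, considering whether $\ell\rho(B\cap U')\leq1$ gives
$$x'(B)\leq\frac1{\theta\ell}+x(B)\,\ell\rho(B\cap U').$$
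By (C3) and Claim~\ref{claim:sparse}, the expected sum of $x'(B)$ over this class is at most $\ell^{-2\eta}+o(\gamma)$.

\emph{Members whose defect is nonempty and avoids $O'\cup H$.} Define $f(u)\coloneqq\min\{1,h\sum_{B\ni u}x(B)\}$ for $u\in U'$, and $f(u)\coloneqq0$ otherwise. The mass of this class is at most $f(A)/h$. The function $f$ is determined by $(W,\tau|_U,D)$, so Claim~\ref{claim:transfer} applies with error $O(\ell^{-18\eta})$. Thus,
$$\frac{\E f(A)}h\leq\E\sum_{B\in\cF}x(B)\,\ell\rho(B\cap U')+\frac\ell h\,O(\ell^{-18\eta})=o(\gamma).$$

\emph{Members whose defect meets $O'\cup H$.} Let $\cF'$ be $\cF$ without this class, and let $\deg'$ count degrees in $\cF'$. The family $\cF'$ is determined by $(W,\sigma|_{O'},\tau|_{U'},D,H)$. Put $\psi\coloneqq\log(1+\deg/\theta)$ and $\psi'\coloneqq\log(1+\deg'/\theta)$; both are $O(\log\ell)$ by (C3). Since $\psi-\psi'\geq(\deg-\deg')/(\theta+\deg)$, the mass of this class is at most $\sum_u\rho(u)(\psi(u)-\psi'(u))$. Apply Claim~\ref{claim:transfer} to $\psi$ as before, and separately to $\psi'$ with the set $O'$, $Z=(D,H)$, and $\kappa=O(h\log\ell)$. This bounds the expected mass by
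$$\frac1\ell\,\E\sum_{u\in A}\big(\psi(u)-\psi'(u)\big)+O(\ell^{-2\eta}\log\ell).$$
If $u\in A\setminus(O'\cup H)$, then every member of $\cF\setminus\cF'$ containing $u$ has a defect of size at least $2$. By (C2), all but $\ell^{1-2\eta}$ such vertices satisfy $\psi(u)-\psi'(u)\leq\ell^{-2\eta}$. As $\E|A\cap O'|+h\leq\ell^{1-2\eta}$, the expected mass is $O(\ell^{-2\eta}\log\ell)=o(\gamma)$.
\end{proof}

\subsection{Proof of the Blocking Lemma}

It remains to extract a clean configuration from an arbitrary blocked edge. Let $\cT$ be a hypergraph on at most $N$ vertices. A vertex $v$ is \emph{$(N,\eps)$-heavy} if the multiplicity of the edge $\{v\}$ exceeds $N^{\eps-1}$ times that of the empty edge. We call $\cT$ \emph{$(N,\eps,\eta)$-blocked} if it has at least $N^{1-\eta}$ such vertices. Write $\cT[P]$ for the subhypergraph induced on $P$, and $\cT/K$ for the hypergraph with an edge $T\setminus K$ for each $T\in\cT$ that meets $K$.

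\begin{lemma}\label{lemma:dichotomy}
Fix $C,s\geq1$, $0<\eps<1$, and $\eta>0$. Let $i_0\coloneqq\lceil20C/\eps\rceil$ and $\eta_i\coloneqq3\cdot100^i\eta$, and assume that $\eta_{i_0}\leq\eps/100$. Let $N$ be large and $\ell\coloneqq N^{1-\eps/2}$. If $\cT$ is $(N,\eps,\eta)$-blocked and has at most $N^C$ edges, each of size at most $s$, then one of the following holds.
\begin{enumerate}[(1)]
\item With probability at least $1/2$, a $(p\ell/N)$-random set $P$ of vertices has this property: $\cT[P\setminus H]$ is $(\ell,\eta_i,\theta)$-clean for some $i<i_0$, some set $H$ with $|H|\leq2\ell^{1-100\eta_i}$, and some $\theta$ such that $2\ell\theta$ is an integer in $[1,N^C]$.
\item There is a set $K$ with $|K|\leq\ell$ such that $\cT/K$ is $(N,\eps/4,\eta_{i_0})$-blocked.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d_0$ be the number of empty edges. With probability $1-o(1)$, we have $|P|\leq\ell$ and $P$ contains at least $3\ell^{1-\eta_0}$ heavy vertices; assume this. Let $e_i$ be the minimum number of edges in $\cT[P\setminus H]$ over all $H$ with $|H|\leq2\ell^{1-\eta_i}$. Since $\ell^{1-\eta_0}N^{\eps-1}\geq N^{\eps/3}$, we have
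$$\max\{1,N^{\eps/3}d_0\}\leq e_0\leq e_1\leq\cdots\leq e_{i_0}\leq N^C.$$
Choose $i<i_0$ with $e_{i+1}\leq N^{\eps/20}e_i$, let $H$ attain $e_{i+1}$, and put $\theta\coloneqq e_i/(2\ell)$. Then $\cT[P\setminus H]$ has at most $2N^{\eps/20}\theta\ell$ edges, and $d_0\leq2N^{-\eps/3}\theta\ell$. This gives (C3). If (C1) failed, we could also delete all vertices of degree at least $\theta$ and be left with at most $d_0+\theta\ell<e_i$ edges, contrary to the definition of $e_i$.

Suppose that (1) is false. Then, for some fixed $i$, with probability $\Omega(1)$ this $i$ is chosen and (C2) fails. Split $P$ uniformly at random into $P'$ and $P''$. For an edge $T\ni v$ in $P$, the probability that $v\in P''$ and $T\setminus\{v\}\subseteq P'$ is at least $2^{-s}$. So there is a constant $c>0$ such that, with probability at least $c$, the set $K\coloneqq P'\setminus H$ has size at most $\ell$, and for at least $c\ell^{1-2\eta_i}$ vertices $v\in P''$ the edge $\{v\}$ has multiplicity at least $c\theta\ell^{-2\eta_i}$ in $\cT/K$. These vertices are $(N,\eps/4)$-heavy in $\cT/K$, because $\cT/K$ has at most $2N^{\eps/20}\theta\ell$ empty edges and
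$$N^{\eps/4-1}\cdot2N^{\eps/20}\theta\ell=2\theta N^{-\eps/5}<c\theta\ell^{-2\eta_i}.$$
Now fix $P'$. There are at most $\exp(\ell^{1-99\eta_i})$ candidates for $K$, and $P''$ contains each vertex outside $P'$ independently with probability at most $\ell/N$. If (2) were false, each candidate of size at most $\ell$ would give fewer than $N^{1-\eta_{i_0}}\leq N\ell^{-3\eta_i}$ heavy vertices. By Chernoff's bound, $P''$ would contain $c\ell^{1-2\eta_i}$ of them with probability at most $\exp(-c\ell^{1-2\eta_i})$. A union bound over the candidates gives $c=o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:BL}]
Let $\eta$ be small in terms of $C$ and $\eps$, and suppose that the conclusion fails. Given that $A$ is red, the expected weight of $\cB\langle A\rangle$ is $\wt(\cB)$. So the expected sum of these weights over all red $A$ is at most $n^{2C}$. Therefore, with probability at least $n^{-C}/2$, the coloring $\sigma$ has a red $A$ for which $\cB\langle A\rangle$ is $(n,\eps,\eta)$-blocked and has weight at most $n^{4C}$. Fix one such $A$ for each such $\sigma$.

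Let $N\coloneqq n^{1-\eps/2}$ and $s\coloneqq\lceil10C/\eps\rceil$. Let $A_0$ be an $(N/2n)$-random subset of $A$, and let $\cT\coloneqq\cB\langle A_0\rangle$. The expected number of edges of $\cT$ of size greater than $s$ is at most $n^{4C}(rN/2n)^s=o(1)$. Hence, with probability $1-o(1)$, the hypergraph $\cT$ is $(N,\eps/2,3\eta)$-blocked, all its edges have size at most $s$, and there are at most $r^sn^{4C}\leq N^{9C}$ of them.

Apply Lemma~\ref{lemma:dichotomy} repeatedly, passing to the quotient whenever (2) holds. Each quotient lowers the maximum edge size, and a blocked hypergraph has a nonempty edge. So (1) holds for some $\cT/K_1/\cdots/K_m$ with $m<s$. We choose $\eta$ so small that the lemma applies at each of these steps. Let $\eps'$, $\ell$, and $\eta'$ be the values of $\eps$, $\ell$, and $\eta_i$ in the last step. Then $\ell\geq n^{1/4}$ and $|K_a|\leq N^{1-2\eps'}\leq\ell^{1-100\eta'}$ for all $a$. Discarding isolated vertices, we may assume that $K_1,\ldots,K_m$, and $H$ are pairwise disjoint. There are $O(1)$ possible pairs $(\ell,\eta')$, so we can fix one for which the whole construction yields a clean hypergraph with probability $\Omega(n^{-C})$.

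Let $\cB^+$ be the family of all sets $B\setminus S$ with $B\in\cB$, $S\subseteq B$, and $|S|\leq s$. It has weight $n^{O(1)}$. With $K\coloneqq K_1\cup\cdots\cup K_m$, the clean hypergraph we have found has the same edges as $\cB'\langle P\rangle$, where
$$\cB'\coloneqq\{B\setminus K:\ B\in\cB,\ |B\cap K|\leq s,\ B\cap H=\emptyset,\ B\cap K_a\neq\emptyset\text{ for all }a\}\subseteq\cB^+.$$
The pair $(\cB',\theta)$ belongs to a fixed set $\mathfrak D$ of size $\exp(O(\ell^{1-100\eta'}\log n))\leq\exp(\ell^{1-80\eta'})$.

Let $q\coloneqq\ell/(2n)\leq n^{-\eps/2}$. Given $\sigma$, the set $P$ is a $pq$-random subset of $A$. We may therefore realize it as the set of vertices of $A\cap Q$ that are blue in $\xi$, where $Q$ is a $q$-random subset of $V$ and $\xi$ is a uniform coloring, with $\sigma$, $Q$, $\xi$ independent. The event $|A\cap Q|>\ell$ has probability $e^{-\Omega(\ell)}$ and can be discarded.

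Expose $Q$ and $\sigma|_{V\setminus Q}$. Let $\cA_Q$ consist of the traces on $Q$, of size at most $\ell$, of the members of $\cA$ that are red outside $Q$. Let $\cB_Q$ consist of the traces on $Q$ of the members of $\cB^+$ that are blue outside $Q$. These families have expected weights at most $\wt(\cA)$ and $\wt(\cB^+)$. A pair $A\in\cA$, $B\in\cB^+$ can survive only if $A\cap B\subseteq Q$, so the sum in~\eqref{eq:moment} for $\cA_Q$ and $\cB_Q$ has expectation at most
$$\wt(\cA)\wt(\cB^+)\max_{i\geq j}\,(i)_jq^i=O\big(\wt(\cA)\wt(\cB^+)\,n^{-\eps j/2}\big).$$
By Markov's inequality, we can fix $Q$ and $\sigma|_{V\setminus Q}$ so that each of these three quantities is at most $n^{C+1}$ times its expectation, while a clean configuration still has conditional probability $\Omega(n^{-C})$. Choose $C'$, independently of $j$, so that $|Q|$, both weights, and the reciprocal of this probability are at most $\ell^{C'}$. Then choose $j$ so large that~\eqref{eq:moment} holds with $C'$. This contradicts Proposition~\ref{prop:clean}.
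\end{proof}

\section{Applications}

\subsection{Coloring hypergraphs with few edges}\label{subsec:color}

We color all but a few vertices at random, and use the Blocking Lemma to show that the rest can be colored by the following form of the LLL. It is also a consequence of the Local Cut Lemma; see~\cite[Subsection~3.2]{Ber}.

\begin{theo}[Erd\H{o}s--Spencer~\cite{ES}]\label{theo:LLL}
Let $(B_i)_{i\in I}$ be finitely many events, and let $\Gamma(i)\subseteq I\setminus\{i\}$ and $x_i\in[0,1)$. Suppose that $\Pr(B_i\mid\bigcap_{l\in S}\overline{B_l})\leq\Pr(B_i)$ whenever $S\subseteq I\setminus(\Gamma(i)\cup\{i\})$ and the condition has positive probability, and that $\Pr(B_i)\leq x_i\prod_{l\in\Gamma(i)}(1-x_l)$ for all $i$. Then, with positive probability, no $B_i$ occurs.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
We may assume $\eps<1$. First, map the vertices independently and uniformly to a set $V$ of size $n^2$. The image $E$ of a given edge satisfies $\E\,r^{n-|E|}\leq(1+r/n)^n\leq e^r$ and $\Pr(|E|<n/2)\leq2^nn^{-n/2}$. Proper colorings pull back along the map. So it suffices to color a hypergraph on $V$ whose edges have sizes in $[n/2,n]$ and whose weight is at most $k\coloneqq2e^rn^{1-\eps}$.

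Let $L\coloneqq100r\log n$, $L'\coloneqq\lceil6rL\rceil$, and $q\coloneqq L/n$. Take a $q$-random set $F\subseteq V$ and a uniform coloring $\sigma$ of $V\setminus F$. A \emph{clause} of color $c$ is a pair $(E,c)$ such that $E$ is an edge and all of $E\setminus F$ has color $c$. Its \emph{variables} are the vertices of $E\cap F$, and its \emph{risk} is $p^{|E\cap F|}$. We need to color $F$ so that no clause has all its variables in its own color. Call the outcome $(F,\sigma)$ \emph{typical} if:
\begin{enumerate}[(T1)]
\item there are at most $ne^{rL}$ clauses, and their total risk is at most $n^{1-3\eps/4}$;
\item every clause has at least $\log n$ and at most $L'$ variables;
\item two clauses of different colors share fewer than $300r^2$ variables.
\end{enumerate}
The outcome is typical with probability $1-o(1)$. Indeed, the expected number of clauses is at most $rke^{rL}$, and the expected total risk is at most $rk$. The expected number of clauses violating (T2) is at most
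$$rk\big(r^{\log n}e^{-L/16}+(erL/L')^{L'}e^{rL}\big)=o(1).$$
Finally, edges $E$, $E'$ with $i$ common vertices form clauses of two given different colors with probability at most $(r^2q)^ie^{2rL}p^{|E|+|E'|}$, and $e^{2rL}=n^{200r^2}$.

Let $\delta\coloneqq n^{-\eps/2}$. A variable is \emph{$c$-loaded} if the clauses of color $c$ that contain it have total risk greater than $\delta$.

\begin{claim}\label{claim:loaded}
There is a constant $s$ such that, with probability $1-o(1)$, for all distinct colors $c$, $c'$, every clause of color $c$ has fewer than $s$ variables that are $c'$-loaded.
\end{claim}
\begin{proof}
By symmetry, we may take $c$ to be red and $c'$ to be blue. Given $F$, let $\cA=\cB$ contain $r^{L'-|E\cap F|}$ copies of $E\setminus F$ for each edge $E$ with $|E\cap F|\leq L'$. This family has weight at most $r^{L'}k$. Fix $C$ with $n^C\geq r^{L'}k+n^2e^{rL}$, and take $\eta$ from Theorem~\ref{theo:BL} for $C$ and $\eps/4$. Call a vertex \emph{heavy} if it satisfies~\eqref{eq:heavy} with $\eps/4$ in place of $\eps$. Let $i\coloneqq\lceil C/\eta\rceil$ and $s\coloneqq600r^2i^2+2$.

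Let $Z$ count the pairs $(E,S)$ in which $E$ gives a red clause with at most $L'$ variables and $S\subseteq E\setminus F$ consists of $i$ heavy vertices. If there are more than $ne^{rL}$ red clauses, set $Z\coloneqq0$ instead. Applying Theorem~\ref{theo:BL} for each fixed $F$, we get
$$\E Z\leq ne^{rL}\big(n^{i(1-\eta)}+n^{-C}n^i\big)\leq2n^{i-1}.$$

Consider a typical outcome in which a red clause, with edge $E$, has $s$ blue-loaded variables. Choose a set $S$ of $i$ of these $s$ variables at random. For $v\in S$, consider the fraction of the blue risk at $v$ that comes from clauses containing another vertex of $S$. By (T3), the sum of these $i$ fractions has expectation at most $300r^2i^2/(s-1)<1/2$. Fix $S$ for which each fraction is below $1/2$.

Form a new outcome by removing $S$ from $F$ and coloring it red. The red clauses come from the same edges as before, and the blue clauses are the old ones that avoid $S$. In the new outcome, $d(\emptyset)\leq r^{L'}n^{1-3\eps/4}$, while $d(\{v\})>r^{L'+1}\delta/2\geq r^{L'}\delta$ for all $v\in S$. So $S$ consists of heavy vertices, and $(E,S)$ is counted by $Z$. The old outcome can be recovered from the new one and $S$, and it is at most $(2rq)^i$ times as likely. Hence the outcomes under consideration have total probability at most $(2rq)^i\,\E Z\leq2(2rL)^i/n=o(1)$.
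\end{proof}

Fix a typical outcome satisfying Claim~\ref{claim:loaded}. From each clause, delete the variables that are loaded in a color other than its own. This removes $O(1)$ variables per clause. Color $F$ uniformly at random, and let $B_i$ be the event that all remaining variables of the $i$th clause receive the color of that clause. Then $\Pr(B_i)$ is $O(1)$ times the risk of the clause, so $\Pr(B_i)=o(1)$ by (T2).

Let $\Gamma(i)$ consist of the clauses of other colors that share a remaining variable with the $i$th clause. Giving all remaining variables of the $i$th clause its color cannot destroy an event $B_l$ with $l\notin\Gamma(i)$. This verifies the first hypothesis of Theorem~\ref{theo:LLL}. Furthermore,
$$\sum_{l\in\Gamma(i)}\Pr(B_l)=O(L'\delta)=o(1),$$
so the second hypothesis holds with $x_i\coloneqq2\Pr(B_i)$. A coloring of $F$ that avoids every $B_i$ extends $\sigma$ to a proper $r$-coloring.
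\end{proof}

\subsection{List coloring of bipartite graphs}\label{subsec:list}

Erd\H{o}s, Rubin, and Taylor~\cite{ERT} showed that the least number of vertices in a bipartite graph that is not $n$-choosable lies between $m(n)$ and $2m(n)$. With the bounds of~\cite{E64,RS}, the largest list chromatic number of an $N$-vertex bipartite graph is therefore $\log_2N-c_N\log_2\log_2N$, where $1/2-o(1)\leq c_N\leq2+o(1)$. Theorem~\ref{theo:main} raises the lower bound on $c_N$ to the value predicted by the Erd\H{o}s--Lov\'asz conjecture.

\begin{corl}
Every bipartite graph with $N$ vertices has list chromatic number at most $\log_2N-(1-o(1))\log_2\log_2N$.
\end{corl}
\begin{proof}
We use the reduction from~\cite{ERT}. Fix a small $\eps>0$ and let $n\coloneqq\lceil\log_2N-(1-2\eps)\log_2\log_2N\rceil$, so that $N\leq n^{1-\eps}2^n$ for large $N$. Lists of size $n$ form an $n$-uniform hypergraph with at most $N$ edges, which has a proper red--blue coloring by Theorem~\ref{theo:main}. Give each vertex on one side of the graph a red element of its list, and each vertex on the other side a blue one.
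\end{proof}

\end{document}
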